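\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{mainprop}[mainthm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\F{\mathbb F}\def\Gm{\mathbb G_m}
\def\O{\mathcal O}\def\E{\mathcal E}\def\U{\mathcal U}\def\V{\mathcal V}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\FF{\mathcal F}
\def\Kb{\overline K}\def\eps{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
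\newcommand{\step}[1]{\medskip\noindent{\bf\fbox{Step #1.}}}
\newcommand{\case}[1]{\medskip\noindent{\bf\underline{Case #1.}}}

\title{Preimages Question on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The preimages question asks whether the rational points that a self-morphism of a projective variety eventually sends into an invariant closed subscheme all arrive there in a bounded number of steps. We show that the answer is yes for every self-morphism of every projective surface, and in particular for $\P^2$. The ground field may be any finitely generated extension of $\Q$, and the points may range over all its extensions of bounded degree. We deduce the same for invariant curves of split maps and iterated skew products in any dimension. We also show that on $\P^2$ the statement fails over every completion of $\Q$.
\end{abstract}

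\maketitle
\tableofcontents

\section{Introduction}

Consider a surjective self-morphism $f$ of a projective variety over a number field, and a closed subscheme $Y$ that $f$ maps into itself. The chain $Y\subset f^{-1}(Y)\subset f^{-2}(Y)\subset\cdots$ usually gains new components at every step. Matsuzawa, Meng, Shibata and Zhang asked whether it nevertheless stops gaining points of bounded degree \cite[Question 8.4(1)]{MMSZ}.

\begin{question}[Preimages Question]\label{q:PIQ}
Suppose that $X$ is a projective variety over a number field $K$, that $f\colon X\to X$ is surjective, and that $Y\subset X$ is an $f$-invariant closed subscheme. Given $d\ge1$, can one find $s_0$ such that
\begin{equation}\label{eq:PIQ}
\bigl(f^{-s-1}(Y)\smallsetminus f^{-s}(Y)\bigr)(L)=\emptyset
\quad\text{whenever } s\ge s_0 \text{ and } [L:K]\le d\ ?
\end{equation}
\end{question}

Let us recall what is known. For $d=1$, Bell, Matsuzawa and Satriano \cite{BMS} treated \'etale morphisms, and the diagonal of $C\times C$ under $g\times g$ for a curve $C$. Matsuzawa and Sano \cite{MS} treated all $d$ when $f$ is \'etale or $\dim Y=0$. Their main theorem is the case $X=\P^1\times\P^1$, $d=1$, over finitely generated fields. Zhong \cite{Zh} settled $X=(\P^1)^n$. Thus for ramified $f$ and $\dim Y>0$, the known results rest on a splitting of $f$ into maps of curves. To our knowledge the question was open for $\P^2$, even when $Y$ is a line.

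We answer it completely in dimension two.

\begin{mainthm}\label{thm:A}
Let $K$ be a finitely generated extension of $\Q$ and $X$ a projective $K$-scheme with $\dim X\le2$. For every $K$-morphism $f\colon X\to X$, every $f$-invariant closed subscheme $Y$ and every $d\ge1$, there is an $s_0$ satisfying \eqref{eq:PIQ}.
\end{mainthm}

No smoothness or polarization is assumed. Since singular and reducible $X$ are allowed, the theorem also has consequences in higher dimension.

\begin{maincor}\label{cor:B}
The conclusion of Theorem \ref{thm:A} holds for $X$ of any dimension, provided that $\dim Y\le1$ and one of the following is satisfied.
\begin{enumerate}
\item There are morphisms of projective $K$-schemes $X=X_r\to\dots\to X_0$, all of whose fibers have dimension at most one, such that $\dim X_0\le2$ and $f$ descends compatibly to each $X_i$.
\item $f$ is a product of self-morphisms of projective $K$-schemes of dimension at most two.
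\end{enumerate}
\end{maincor}

The proof for $\P^1\times\P^1$ in \cite{MS} establishes the stronger statement for $\Q_p$-points, for a suitable $p$. Such local statements were known to fail on $\P^2\times\P^2$ \cite[Section 6.2]{BMS}. They already fail on $\P^2$, so Theorem \ref{thm:A} cannot be obtained in that way.

\begin{mainprop}\label{prop:C}
Let $f[x:y:z]=[x^2+2xz:y^2-xy:z^2]$ and $Y=\{y=0\}\subset\P^2_\Q$. Then $(f^{-s-1}(Y)\smallsetminus f^{-s}(Y))(\Q_v)$ is infinite for every $s\ge0$ and every place $v$ of $\Q$.
\end{mainprop}

Here is the plan of the proof of Theorem \ref{thm:A}. A counterexample produces a tower of curves $\cdots\to W_2\to W_1\to W_0$ over an invariant curve, each with infinitely many points of bounded degree. Faltings' theorem and reduction modulo $p$ show that $f$ is polarized and that the $W_n$ are rational curves of unbounded degree. Towers and Faltings' theorem were used for polynomial maps in \cite[Theorem 1.6]{BMS} and \cite[Section 4]{MS}; see also \cite{JX} for gonality arguments in one-parameter families. The difficulty here is to exclude the rational curves. We derive three incompatible consequences of their existence.
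\begin{enumerate}
\item No curve has an infinite forward orbit of bounded degree.
\item Some ramification curve of $f$ has an infinite forward orbit.
\item The forward orbit of every ramification curve has bounded degree.
\end{enumerate}
For (1) we use orbifolds in the manner of Pakovich \cite{Pa16,Pa20}. For (2) we use log canonical models, as Wahl \cite{Wa} and Broustet--H\"oring \cite{BH} did for endomorphisms. The main step is (3). It applies Bogomolov's method of symmetric differentials \cite{Bo} to fiber powers of $f^m$, and compares two widely separated levels of the tower.

\begin{remark}
We do not settle Question \ref{q:PIQ} in dimension three or more. The Bombieri--Lang conjecture could play the role of Faltings' theorem there, but it does not by itself exclude towers of rational varieties, and our proofs of (2) and (3) are specific to surfaces. Our $s_0$ is not effective.
\end{remark}

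\noindent{\bf Notation.}
\begin{enumerate}
\item $K$ is a finitely generated extension of $\Q$, and we fix $\Kb\subset\C$. Points, curves and components are geometric unless a field is specified. The degree of a point $x$ is $[K(x):K]$.
\item Intersection numbers on normal projective surfaces are those of Mumford, and $\equiv$ is numerical equivalence. The positive part of a divisor $D$ is $D^+$.
\item A surjective self-morphism $f$ of a projective variety is finite. On a normal surface, a \emph{ramification curve} is an irreducible curve along which $f$ is ramified. We call $f$ \emph{postcritically finite} if every ramification curve has a finite forward orbit.
\item A set $T$ is \emph{totally invariant} if $f^{-1}(T)=T$.
\end{enumerate}

\noindent{\bf Organization of the paper.}
Section \ref{s:red} reduces Theorem \ref{thm:A} to the non-existence of towers, whose first properties are found in Section \ref{s:tow}. Statements (1) and (2) are proved in Sections \ref{s:fib} and \ref{s:pcf}. Section \ref{s:pre} prepares for the proof of (3), which occupies Section \ref{s:deg}. The results stated above are deduced in Section \ref{s:end}.

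\section{Reduction to towers of curves}\label{s:red}

Finitely many $K$-schemes of finite type, and morphisms between them, can be spread out over a finitely generated subring $A\subset K$. We take projective models of projective schemes and denote models by calligraphic letters. For infinitely many $p$ there is an embedding $K\to\Q_p$ sending $A$ into $\Z_p$ \cite[Proposition 2.5.3.1]{BGT}, and we extend it to $\Kb\to\overline{\Q}_p$. We call a finite extension $k$ of such a $\Q_p$ a \emph{good local field} for the given data. As $\Q_p$ has finitely many extensions of each degree, a large enough $k$ contains all extensions of $K$ of degree at most $d$.

The following lemma is a variant of the argument in \cite[Section 3]{MS}.

\begin{lemma}\label{lem:back}
Let $f$ be a self-morphism of a projective $K$-scheme $X$, let $Y$ be an invariant closed subscheme, and let $k$ be a good local field with residue field $\F$.
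\begin{enumerate}
\item If the orbit of $x\in\X(\F)$ meets $\Y$, then $f^s(x)\in\Y$ for all $s\ge\#\X(\F)$.
\item If $x_n\in X(k)$ satisfy $f(x_{n+1})=x_n$ for $n\ge0$ and $x_0\in Y$, then $x_n\in Y$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is clear. For (2), reduce to the finite set $\X(\O_k/p^r)$. There $x_n$ has preimages of every order, so it is periodic, and hence it lies in the forward orbit of $x_0$. Thus $x_n\in\Y(\O_k/p^r)$ for every $r$.
\end{proof}

\begin{definition}
Let $f$ be a surjective self-morphism of a normal, geometrically irreducible projective surface $X$ over $K$. A \emph{tower} is a sequence $(W_n)_{n\ge0}$ of geometrically irreducible curves in $X$, defined over $K$, such that
\[
f(W_0)=W_0\ne W_1,\qquad f(W_{n+1})=W_n,
\]
and such that, for some $d$, every $W_n$ has infinitely many points of degree at most $d$.
\end{definition}

The $W_n$ are pairwise distinct: if $W_n=W_m$ with $n>m$, then applying $f^{n-1}$ gives $W_1=W_0$. A tower remains one over a finite extension of $K$, and $(W_{rn})_n$ is a tower for $f^r$. We will enlarge $K$ by finite extensions without further comment.

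\begin{lemma}\label{lem:make}
Let $f$ be a surjective self-morphism of a normal, geometrically irreducible projective variety $X$ over $K$. Let $V_n$ $(n\ge1)$ be irreducible subvarieties with $f(V_{n+1})=V_n$, in each of which the points of degree at most $d$ are dense. Then all $V_n$ are defined over one finite extension of $K$. If moreover $X$ is a surface and $V_1$ is a preperiodic curve that is not periodic, then some iterate of $f$ has a tower over that extension.
\end{lemma}

\begin{proof}
Some point of $V_n$ of degree at most $d$ lies on no other Galois conjugate of $V_n$. So the field of definition of $V_n$ has degree at most $d$ over $K$. These fields increase with $n$, hence stabilize. For the last claim, choose $r\ge1$ with $f^{2r}(V_1)=f^r(V_1)$, and put $W_0=f^r(V_1)$ and $W_n=V_{1+(n-1)r}$ for $n\ge1$.
\end{proof}

\begin{proposition}\label{prop:red}
If Theorem \ref{thm:A} is false, then a tower exists for some $K$, $X$ and $f$.
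\end{proposition}

\begin{proof}
Take a counterexample. We may assume that $X$ is reduced. Replacing $X$ with $f^m(X)$ for large $m$ makes $f$ surjective, and then $f$ permutes the components of $X$. After enlarging $K$ and passing to an iterate, we may assume that $X$ is geometrically irreducible. After increasing $d$, we may replace $X$ with its normalization and $Y$ with its inverse image.

For $n\ge1$, let $\Sigma_n$ be the set of points of degree at most $d$ in $f^{-n}(Y)\smallsetminus f^{-n+1}(Y)$. Since $f(\Sigma_{n+1})\subset\Sigma_n$, all $\Sigma_n$ are non-empty. The Zariski closures of $f^m(\Sigma_{n+m})$ decrease with $m$. They stabilize at a non-empty set $Z_n$, and $f(Z_{n+1})=Z_n$. Choose components $V_n\subset Z_n$ of maximal dimension with $f(V_{n+1})=V_n$. Then $\Sigma_n\cap V_n$ is dense in $V_n$. In particular $V_1\not\subset Y$ and $f(V_1)\subset Y$.

By Lemmas \ref{lem:make} and \ref{lem:back}(2), the $V_n$ are not points. As $\dim V_1\le\dim Y<\dim X$, they are curves on a surface. The curves $f^j(V_1)$ with $j\ge1$ are components of $Y$, so $V_1$ is preperiodic and not periodic. Now apply Lemma \ref{lem:make}.
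\end{proof}

\section{Degree and genus in a tower}\label{s:tow}

In Sections \ref{s:tow}--\ref{s:deg} we assume that $(W_n)$ is a tower for $f\colon X\to X$. Let $\xi_n\colon C_n\to W_n\subset X$ be the normalization. The map $f$ induces morphisms $C_{n+1}\to C_n$, and we put
\[
\delta_n=\deg(C_n\to C_0),\qquad q=\deg(f|_{W_0}),\qquad \FF=\bigcup_n\Kb(C_n).
\]

For a large good local field $k$, the sets $C_n(k)$ are compact and non-empty. Hence
\begin{equation}\label{eq:lim}
\varprojlim C_n(k)\ne\emptyset .
\end{equation}
By Lemma \ref{lem:back}(2), every $(z_n)$ in this limit has $\xi_1(z_1)\in W_0$. In particular $W_0\cap W_1\neq\emptyset$.

\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item We have $q\ge2$ and $\deg f=q^2$, and there is a very ample divisor $H$ with $f^*H\equiv qH$.
\item The degrees $N_n:=H\cdot W_n=N_0\delta_n/q^n$ tend to infinity.
\item Every $C_n$ has genus at most one.
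\end{enumerate}
\end{proposition}

\begin{proof}
(1) On numerical classes of Weil divisors we have $f_*f^*=\deg f$, so $f_*$ is invertible. Hence $W_n\equiv\delta_nq^{-n}W_0$ and $f^*W_0\equiv q^{-1}(\deg f)W_0$. Distinct curves that meet have positive intersection number, so $W_0\cdot W_1>0$, and thus $W_0^2>0$. Computing $(f^*W_0)^2$ gives $\deg f=q^2$. As $f$ is not injective, $q\ge2$.

The isometry $f^*/q$ fixes a class of positive square. By the Hodge index theorem, it generates a group with compact closure. This closure preserves the space of Cartier classes and its ample cone, so averaging yields a fixed ample class. The fixed subspace is rational, so it contains a very ample divisor.

(2) The formula is the projection formula. Embed $X$ by $H$, and spread out so that the models of $W_0$ and $W_1$ meet in a scheme finite over $A$. For a good local field, let $\overline W_n$ be the support of the special fiber of the closure of $W_n$. It is a curve of degree at most $N_n$ over the finite residue field. Moreover $f(\overline W_{n+1})=\overline W_n$ and $f(\overline W_0)=\overline W_0\ne\overline W_1$, so the $\overline W_n$ are pairwise distinct. A projective space over a finite field contains only finitely many curves of bounded degree, so $N_n\to\infty$.

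(3) A curve with infinitely many points of degree at most $d$ has geometric gonality at most $2d$ \cite{AH,Fr}. The proof uses only the Mordell--Weil theorem and Faltings' theorem \cite{Fa}, both of which hold over finitely generated fields. So there is a non-constant $u\in\Kb(C_n)$ of degree at most $2d$. By the primitive element theorem, $\Kb(C_n)=\Kb(u,v)$ for some ratio $v$ of two sections of $H$. Castelnuovo's inequality then bounds the genus by $g(C_n)\le2dN_n$. For $n\ge m$, the Riemann--Hurwitz formula gives
\[
2g(C_m)-2\le\frac{\delta_m}{\delta_n}\,4dN_n=4d\,\delta_mN_0\,q^{-n}.
\]
Let $n\to\infty$.
\end{proof}

We fix $H$ from now on. The next lemma excludes towers that come from isogenies.

\begin{lemma}\label{lem:euc}
Let $G$ be $\Gm$ or an elliptic curve, and let $\theta\colon G\to C_m$ be non-constant, where $m\ge1$. Then no compositum $\Kb(G)\FF$ over $\Kb(C_m)$ is unramified at all points of $G$.
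\end{lemma}

\begin{proof}
Suppose otherwise. For $n\ge m$, let $G_n\to G$ be the finite \'etale cover with function field $\Kb(G)\Kb(C_n)$. Its degree $M_n$ is a product of integers not exceeding $q^2$. The curve $G_n$ is one of at most $\deg\theta$ components of the normalization of $G\times_{C_m}C_n$. As in Lemma \ref{lem:make}, we may therefore assume that all $G_n$ are defined over $K$. Each has points of degree at most $d\deg\theta$.

Let $\psi\colon G\to C_1\to X$ be the composite. Spread out so that $G$ has good reduction and $\psi^{-1}(\mathcal W_0)$ has at most $b$ points in every geometric fiber, for some $b$. Take a good local field $k\supset\Q_p$ over which every $G_n$ has a point. Fix a prime $\ell>\max\{b,q^2,p\}$, and enlarge $k$ so that $\mathcal G(\F)$ has an element of order $\ell$. Then $M_n\mathcal G(\F)$ has more than $b$ elements for every $n$.

We claim that for each $n$ there is a finite totally ramified extension $k'/k$ such that every element of some coset of $M_n\mathcal G(\F)$ is the reduction of the image of a point of $G_n(k')$. If $G$ is elliptic, then $G_n\to G$ is an isogeny over $k$ followed by a translation, and the dual isogeny shows that $k'=k$ works. If $G=\Gm$, the cover has the form $t\mapsto ct^{M_n}$ with $c\in k^\times$, and it suffices to adjoin an $M_n$-th root of a uniformizer.

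Take $n>\#\X(\F)$. The map $\psi$ sends each element of the coset to a point $f^{n-1}(x)$, where $x\in\X(\F)$ and $f^n(x)\in\mathcal W_0$. By Lemma \ref{lem:back}(1), the whole coset lies in $\psi^{-1}(\mathcal W_0)$. This contradicts the choice of $b$.
\end{proof}

\begin{corollary}\label{cor:rat}
\begin{enumerate}
\item Every $C_n$ has genus zero.
\item A resolution of $X_\C$ has finitely generated Picard group.
\item If $T\subset X$ is finite and totally invariant, then $\#\xi_n^{-1}(T)\le1$ for all $n\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $C_m$ has genus one, then $C_n\to C_m$ is \'etale for all $n\geq m$, contrary to Lemma \ref{lem:euc}.

(2) The Albanese map of the resolution contracts the rational curves $W_n$. These have unbounded degree, so the map is constant.

(3) Put $s_n=\#\xi_n^{-1}(T)$, so that $s_n\le N_n\#T$. By Riemann--Hurwitz,
\[
s_n-2\ge(\delta_n/\delta_m)(s_m-2)\qquad(n\ge m).
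\]
Since $N_n/\delta_n\to0$, we get $s_m\le2$ for all $m$. If $s_m=2$, then equality holds for all $n\ge m$. So $C_n\to C_m$ is \'etale over $C_m\smallsetminus\xi_m^{-1}(T)\simeq\Gm$, contrary to Lemma \ref{lem:euc}.
\end{proof}

\section{Morphisms preserving a family of curves}\label{s:fib}

In this section we show that a tower is incompatible with an invariant family of curves. The orbifold argument in the first proposition follows ideas of Pakovich \cite{Pa16,Pa20}.

\begin{proposition}\label{prop:fib}
There is no surjective morphism $\pi\colon X\to B$ onto a smooth projective curve such that $\pi\circ f=g\circ\pi$ for some $g\colon B\to B$.
\end{proposition}

\begin{proof}
Suppose that $\pi$ exists. A fiber $F$ satisfies $f^*F\equiv(\deg g)F$, and intersecting with $f^*H$ gives $\deg g=q$. Since $W_n^2>0$, the maps $t_n=\pi\circ\xi_n$ are non-constant. So we may take $B=\P^1$. We have $t_n=g(t_{n+1})$. Put $\FF_0=\bigcup_n\Kb(t_n)\subset\FF$.

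For $1\le n\le i$, let $B_{n,i}\to B$ be the cover given by the extension $\Kb(C_n)(t_i)/\Kb(t_i)$. The curve $B_{n,i}$ is rational, because $C_i$ dominates it. The degree of the cover is non-increasing in $i$, and its eventual value is $m_n=[\Kb(C_n)\FF_0:\FF_0]$. Call $(n,i)$ \emph{stable} if the degree is $m_n$. In that case $B_{n,i+r}$ is the whole normalized pullback of $B_{n,i}$ by $g^r$, and it has at most $2m_n-2$ branch points.

Let $\nu_{n,i}(x)$ be the least common multiple of the ramification indices of $B_{n,i}$ over $x\in B$. For stable $(n,i)$ we have
\begin{equation}\label{eq:abh}
\nu_{n,i}(g^r(y))\ \text{ divides }\ e_{g^r}(y)\,\nu_{n,i+r}(y),
\end{equation}
where $e_{g^r}(y)$ is the ramification index of $g^r$ at $y$. Let $\nu(x)\in\Z_{\ge1}\cup\{\infty\}$ be the least common multiple of the $\nu_{n,i}(x)$ over all stable pairs.

The sequence $q^{-r}\#g^{-r}(x)$ is non-increasing. Its limit $\vartheta(x)$ satisfies
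\begin{equation}\label{eq:theta}
q\,\vartheta(x)=\sum_{g(y)=x}\vartheta(y),\qquad \sum_{x\in B}(1-\vartheta(x))\le2,
\end{equation}
the latter by Riemann--Hurwitz. Fix finitely many stable pairs. By \eqref{eq:abh}, all the corresponding $\nu_{n,i}(x)$ divide $e_{g^r}(y)$ for every $y\in g^{-r}(x)$, with a number of exceptions bounded independently of $r$. Hence $\vartheta(x)\le1/\nu(x)$, and so $\sum_x(1-1/\nu(x))\le2$.

\case{1} Suppose $\sum_x(1-1/\nu(x))<2$. The orbifold $(B,\nu)$ then has finite fundamental group, whose order bounds every $m_n$. So $\FF/\FF_0$ is finite, and therefore $\bigcup K(C_n)$ is finite over $\bigcup K(t_n)$.

Choose a periodic point $b\notin\pi(W_0\cap W_1)$ of $g$, which we may assume to be $K$-rational. Going backwards around its cycle defines a $K$-rational place of $\bigcup K(t_n)$ at which $t_1=b$. An extension of this place to $\bigcup K(C_n)$ has residue field $K'$ finite over $K$. Its centers form an element $(z_n)\in\varprojlim C_n(K')$. Lemma \ref{lem:back}(2) over $K'$ gives $\xi_1(z_1)\in W_0\cap W_1$, contrary to the choice of $b$.

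\case{2} Suppose $\sum_x(1-1/\nu(x))=2$. Then $\vartheta=1/\nu$ everywhere. Let $\nu(x)<\infty$. By \eqref{eq:abh} we have $\vartheta(y)\le e_g(y)\vartheta(x)$ whenever $g(y)=x$, and \eqref{eq:theta} forces equality. Thus $\nu(x)=e_g(y)\nu(y)$. Iterating this, we see that for stable $(n,i)$ the ramification indices of $\Kb(C_n)(t_i)/\Kb(t_1)$ over $x$ divide $\nu(x)$.

The signature of $(B,\nu)$ is one of
\[
(\infty,\infty),\ (2,2,\infty),\ (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).
\]
So there is a finite Galois cover $G'\to B\smallsetminus\nu^{-1}(\infty)$ with ramification indices $\nu$, where $G'$ is $\Gm$ or an elliptic curve. Regard $\Kb(G')$ as an extension of $\Kb(t_1)$. By Abhyankar's lemma, $\Kb(G')\FF$ is unramified over $G'$. The \'etale cover $G$ of $G'$ with function field $\Kb(G')\Kb(C_1)$ now contradicts Lemma \ref{lem:euc}.
\end{proof}

\begin{proposition}\label{prop:web}
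If an irreducible curve $R\subset X$ has an infinite forward orbit, then the degrees $H\cdot f^j(R)$ are unbounded.
\end{proposition}

\begin{proof}
Suppose that they are at most $N$. In the Chow variety of integral curves on $X$ of degree at most $N$, let $Z$ be the closure of $\{f^j(R)\mid j\ge j_0\}$, where $j_0$ is so large that $Z$ no longer depends on it. Consider the closed set of pairs $(D,D')\in Z\times Z$ with $f(D)=D'$. Its first projection is injective, its second has finite fibers, and both have dense image. So $f$ induces a dominant rational self-map $g$ of $Z$. After passing to an iterate, $g$ preserves a component $Z_0$ of positive dimension. All members of $Z_0$ have the same degree, so $f^l|_D$ has degree $q^l$ for general $D\in Z_0$.

We claim that $\dim Z_0=1$. Fix $l$ with $q^l>N^2$. For a general pair $(x,D)$ with $x\in D\in Z_0$, the curve $D$ contains $q^l$ points of the finite set $f^{-l}(f^l(x))$. If $\dim Z_0\ge2$, a general $x$ occurs in infinitely many such pairs. Two distinct members of $Z_0$ then share $q^l$ points, contrary to B\'ezout's theorem.

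Let $B$ be the smooth projective model of $Z_0$, and let $X'$ be the normalization of the closure in $X\times B$ of the general members of the family. Then $f\times g$ induces a surjective self-morphism $f'$ of $X'$, and $X'\to X$ is surjective and generically finite. The curves in $X'$ that dominate $W_n$ form a finite non-empty set. So we can choose such curves $V_n$ with $f'(V_{n+1})=V_n$. Each has infinitely many points of degree at most $d\deg(X'/X)$, and $V_1$ is preperiodic but not periodic. By Lemma \ref{lem:make}, an iterate of $f'$ has a tower. This contradicts Proposition \ref{prop:fib} for $X'\to B$.
\end{proof}

\section{Postcritically finite morphisms}\label{s:pcf}

We first recall some facts on surface singularities; see \cite{Fu,FH} and \cite[Section 4.1]{KM}. Let $Q\subset X$ be a reduced curve. For a projective birational morphism $X'\to X$ with $X'$ normal, let $\Delta_{X'}$ be the sum of the strict transform of $Q$ and the reduced exceptional divisor. There is a unique $X'=X(Q)$, the \emph{log canonical modification}, such that $(X',\Delta_{X'})$ is log canonical and $K_{X'}+\Delta_{X'}$ is ample over $X$. It is the relative log canonical model of every log canonical pair $(X',\Delta_{X'})$, and on surfaces this model is reached by contracting curves. A log canonical surface pair remains log canonical when its boundary decreases. Hence $Q\subset Q'$ yields a morphism $X(Q')\to X(Q)$ over $X$. Finally, the reduced boundary of a log canonical surface pair has at most two branches at any point.

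\begin{proposition}\label{prop:pcf}
The morphism $f$ is not postcritically finite.
\end{proposition}

\begin{proof}
Suppose that it is. Let $Q$ be the union of $W_0$, $W_1$ and the forward orbits of the ramification curves. Then $f(Q)\subset Q$, and every branch curve of every $f^n$ lies in $Q$.

\step{1} Let $\Sigma=\Sing Q\cup(Q\cap\Sing X)$, a finite set containing $W_0\cap W_1$. Suppose that $x\in Q$ and $f(x)\notin\Sigma$. By purity of the branch locus, the germ of $f$ at $x$ is a cyclic cover of a smooth germ, branched at most along a smooth curve. So $X$ and $f^{-1}(Q)\supset Q$ are smooth at $x$. This proves $f(\Sigma)\subset\Sigma$.

Put $X_n=X(f^{-n}(Q))$. By the logarithmic ramification formula \cite[Proposition 5.20]{KM}, the normalization of $X_0$ in the field extension given by $f^n$ has the defining properties of $X_n$. So $f^n$ lifts to a finite morphism $h_n\colon X_n\to X_0$. Since $Q\subset f^{-n}(Q)$, there is also a birational morphism $b_n\colon X_n\to X_0$ over $X$.

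Let $\mathcal N$ be the finite set of exceptional curves of $X_0\to X$, viewed as divisorial valuations. The exceptional curves of $X_n\to X$ are exactly the divisorial valuations that $f^n$ sends into $\mathcal N$. The existence of $b_1$ therefore gives $f(\mathcal N)\subset\mathcal N$.

Keeping $Q$, pass to an iterate so that $f(\Sigma)$ and $f(\mathcal N)$ consist of fixed elements. The new tower still satisfies $W_n\subset f^{-n}(Q)$ and $f(W_0\cap W_1)\subset\Sigma$.

\step{2} Let $P\in\Sigma$ be a fixed point, and let $E\in\mathcal N$ be a fixed valuation centered at $P$. We show that $f$ sends no other divisorial valuation centered at $P$ to $E$. Let $e$ be the ramification index of $h_1$ along $E$, and let $m$ be the degree of $h_1|_E$.

Take a log resolution $V\to X_0$ of $(X_0,\Delta_{X_0})$, and let $V_n$ be its normalization in the extension given by $f^n$. The finite morphism $V_n\to V$ is branched only along a simple normal crossing divisor containing $E$. Locally it is an intermediate cover of some $(z,w)\mapsto(z^a,w^a)$, so the components of the inverse image of $E$ are disjoint. The projection formula gives
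\[
(E^2)_{V_n}=(m/e)^n\,(E^2)_V .
\]
On the other hand, the birational morphisms $V_n\to X_n\xrightarrow{b_n}X_0$ give $(E^2)_{V_n}\le(E^2)_{X_0}<0$. Hence $m\ge e$.

For the opposite inequality we use dual divisors, as in \cite{GR}. Let $Z$ be the $\Q$-divisor on $X_0$, supported over $P$, with $Z\cdot E=-1$ and with degree zero on all other exceptional curves. The fibers over $P$ are connected and negative definite, so $b_1^*Z$ has a positive coefficient $z_{E'}$ along every curve $E'\subset X_1$ over $P$. Computing $-b_1^*Z\cdot h_1^*Z$ by the projection formula, once for $b_1$ and once for $h_1$, we get
\[
e\,z_E=\sum_{E'\text{ over }P,\ h_1(E')=E}\deg(h_1|_{E'})\,z_{E'} .
\]
The term $E'=E$ equals $mz_E\ge ez_E$. So there is no other term, as claimed.

\step{3} Let $P\in\Sigma$ be a fixed point and $E'\subset X_n$ a curve over $P$. Then $f^{n+1}(E')$ is a fixed element of $\mathcal N$, and by Step 2 it equals $E'$. So $b_n$ contracts no curve over $P$, and it is an isomorphism over a neighborhood of $P$. Let $E_P\subset X_0$ be the reduced fiber over $P$, possibly a single point, and let $W_n'\subset X_0$ be the strict transform of $W_n$. We obtain two facts.
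\begin{itemize}
\item $h_1\circ b_1^{-1}$ induces a self-morphism $f_P$ of $E_P$, which maps the finite set $E_P\cap W_0'$ into itself.
\item Each point of $E_P$ lies on at most two of the curves $W_n'$, because $W_0',\dots,W_n'$ belong to the log canonical boundary on $X_n$.
\end{itemize}

Take a large local field $k$ that is good for $(X,f,W_0,\Sigma)$ and for all $(E_P,f_P,E_P\cap W_0')$. Take $(z_n)$ as in \eqref{eq:lim}. Since $\xi_1(z_1)\in W_0\cap W_1$, we have $\xi_0(z_0)\in\Sigma$. By Lemma \ref{lem:back}(2), all $\xi_n(z_n)$ lie in $\Sigma$, so they all equal one fixed point $P$. The images $y_n\in W_n'$ of the $z_n$ then lie in $E_P(k)$ and satisfy $f_P(y_{n+1})=y_n$. By Lemma \ref{lem:back}(2) again, all $y_n$ lie in the finite set $E_P\cap W_0'$. This contradicts the second fact.
\end{proof}

\section{Preliminaries on nef classes}\label{s:pre}

In this section and the next we work over $\C$. Ultrafilters are non-principal ultrafilters on $\Z_{\ge0}$. Once an ultrafilter $\U$ is chosen, ``almost all $n$'' means all $n$ in a member of $\U$. We use $\Q$-twisted bundles $\E\langle D\rangle$ as in \cite[Section 6.2]{La}, and $\P(\E)$ parametrizes quotient lines. We need two known results.

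\begin{itemize}
\item (Siu, \cite[Theorem 2.2.15]{La}.) If $A$ and $A'$ are nef $\Q$-divisors on a projective variety of dimension $r$, and $A^r>rA^{r-1}\cdot A'$, then $A-A'$ is big.
\item (Bogomolov and Jouanolou, \cite{Bo,Jo,De}.) Let $\Gamma$ be a smooth projective surface and $S\subsetneq\P(\Omega_\Gamma)$ a closed subset. The irreducible curves in $\Gamma$ whose tangent lifts lie in $S$ have bounded degree.
\end{itemize}

The following inequality will compare two levels of the tower. What matters is that its right-hand side is quadratic in $c'$.

\begin{proposition}\label{prop:ineq}
Let $\Gamma$ be a smooth projective surface with a nef and big divisor $H_\Gamma$, and write $\mu(D)=D\cdot H_\Gamma/H_\Gamma^2$. Let $\U$ be an ultrafilter. For almost all $n$, let $\gamma_n\colon\widetilde C_n\to\Gamma$ be a morphism from a smooth projective curve of bounded genus, and assume that the $H_\Gamma$-degrees of the image curves tend to infinity. Put
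\[
\beta(D)=\lim_{\U}\frac{\deg\gamma_n^*D}{\deg\gamma_n^*H_\Gamma}.
\]
Let $\E'\subset\E\subset\Omega_\Gamma$ be locally free subsheaves of rank two, and let $\eta\in\Q_{>0}$. Suppose that $\E\langle\eta H_\Gamma\rangle$ and $\E'\langle\eta H_\Gamma\rangle$ are nef, with first Chern classes $c$ and $c'$. Then
\[
\beta(c)\,\bigl(\beta(c')-6\eta\bigr)\le3\,\mu(c')^2 .
\]
\end{proposition}

\begin{proof}
The form $\beta$ is non-negative on effective divisors, and it is finite because $H_\Gamma$ is big. By Siu's criterion, $tH_\Gamma-c$ is big for $t>2\mu(c)$. Hence $0\le\beta(c)\le2\mu(c)$, and we may assume that $\mu(c)>0$. In the rest of the proof, all intersection numbers are divided by $H_\Gamma^2$.

Take a smooth projective threefold $Z$ that dominates $\P(\E)$ and $\P(\E')$ birationally. Let $L$ and $L'$ be the pullbacks to $Z$ of the two nef classes $\O(1)+\eta H_\Gamma$. The inclusion $\E'\subset\E$ shows that $L-L'$ is represented by an effective divisor that does not dominate $\Gamma$. Therefore
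\[
L^3-LL'^2=L(L+L')(L-L')\ge0,\qquad (L-L')^2c'\le0 .
\]
For the second inequality, approximate $c'$ by rational multiples of general very ample curves. Over such a curve, $L-L'$ is supported in the fibers of a fibered surface, so its square is not positive.

As $L^2c'=cc'$ and $L'^2c'=c'^2$, the second inequality says that $2LL'c'\ge cc'+c'^2$. Let $c_2'$ be the second Chern class of $\E'\langle\eta H_\Gamma\rangle$. We have $L'^2=L'c'-c_2'$ and $c'^2-c_2'=L'^3\ge0$. Thus
\[
L^3\ge LL'^2=LL'c'-c_2'\ge\tfrac12(cc'-c'^2).
\]
Also $\mu(c')\le\mu(c)$, and $c'^2\le\mu(c')^2$ by the Hodge index theorem. So for rational $s>\mu(c')^2/(4\mu(c))$,
\begin{align*}
(L+sH_\Gamma)^3-\tfrac12(L+sH_\Gamma)^2c'
&=L^3+3s\mu(c)+3s^2-\tfrac12cc'-s\mu(c')\\
&\ge2s\mu(c)-\tfrac12\mu(c')^2>0 .
\end{align*}
By Siu's criterion, a multiple of $L+sH_\Gamma-c'/6$ is represented by an effective divisor on $\P(\E)$.

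The image of $\gamma_n^*\E\to\Omega_{\widetilde C_n}$ defines a lift of $\gamma_n$ to $\P(\E)$, which agrees generically with the tangent lift. On this lift $\O(1)$ has degree at most $2g(\widetilde C_n)-2$. By the theorem of Bogomolov and Jouanolou, almost all the lifts are not contained in the above divisor. Hence $\eta+s-\beta(c')/6\ge0$, and so
\[
\beta(c')-6\eta\le\frac{3\mu(c')^2}{2\mu(c)} .
\]
Multiplying by $\beta(c)\le2\mu(c)$ finishes the proof.
\end{proof}

\noindent{\bf The Picard--Manin space.}
We recall what we need from \cite[Sections 1 and 2]{BFJ}. From now on, a \emph{model} is a smooth projective surface with a birational morphism to $X$. A \emph{Cartier class} is a real numerical divisor class on a model, identified with its pullbacks to higher models. The Cartier classes have a completion $\mathbb H$, to which the intersection form extends, and $\|a\|=\sqrt{-a^2}$ is a Hilbert norm on $H^\perp\subset\mathbb H$. A linear form on Cartier classes that is non-negative on effective divisors is given by a unique $\beta\in\mathbb H$, and $\beta^2\ge0$. If $\beta\cdot H=1$, it follows that
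\begin{equation}\label{eq:CS}
|\beta\cdot a|\le\|a\|\qquad(a\in H^\perp).
\end{equation}
The operators $f^*$ and $f_*$ on $\mathbb H$ are bounded and adjoint, they preserve Cartier classes, and $(f^*a)^2=q^2a^2$.

We also use flattening in the following form. If $p\colon\Gamma\to X$ is a surjective morphism from an integral projective surface, then there is a model whose normalization in $\C(\Gamma)$ dominates $\Gamma$.

\section{Degrees of postcritical curves}\label{s:deg}

The goal of this section is the following theorem. Recall that $f$ is assumed to have a tower.

\begin{theorem}\label{thm:deg}
For every ramification curve $R$ of $f$, the degrees $H\cdot f^j(R)$ are bounded.
\end{theorem}

\begin{proof}
In Steps 1 and 2 we show that the vanishing order of the Jacobian of $f^m$ is nearly constant on the fibers of $C_{n+m}\to C_n$, for suitable large $n$. Steps 3 to 5 deduce the theorem from this.

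\step{1} \emph{The Jacobian defect.}
For a surjective morphism $p\colon\Gamma\to X$ from a smooth projective surface, let $\Omega_p$ be the image of $p^*\Omega_X\to\Omega_\Gamma$. Any finite sum of such sheaves becomes locally free after blowing up $\Gamma$, and from then on its formation commutes with pullback.

Fix a model $\rho\colon X^\circ\to X$ on which $\Omega_{f\rho}\subset\Omega_\rho$ are locally free. Put $\kappa=c_1(\Omega_\rho)$, and let $J$ be the zero divisor of $\det\Omega_{f\rho}\to\det\Omega_\rho$. The components of $J$ that are not contracted by $\rho$ are exactly the ramification curves. We keep the name $\xi_n$ for the lift of $\xi_n$ to any model. Since $H$ is big on $X^\circ$, there is a constant $M$ such that, for all large $n$, the divisor $\xi_n^*J$ is defined and has degree at most $MN_n$. We consider only such $n$.

Let $\widetilde C_{n,m}\to C_n$ be the Galois closure of $C_{n+m}\to C_n$. There are $\delta_{n+m}/\delta_n$ morphisms $\sigma\colon\widetilde C_{n,m}\to C_{n+m}$ over $C_n$. Write $\sigma^{(j)}$ for the composite of $\sigma$ with $C_{n+m}\to C_{n+j}$, and put
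\[
J_\sigma=\sum_{j=1}^m(\xi_{n+j}\circ\sigma^{(j)})^*J,\qquad
\eps(n,m)=\max_{\sigma,\tau}\frac{\deg(J_\sigma-J_\tau)^+}{N_n\deg(\widetilde C_{n,m}/C_n)} .
\]
This ratio does not change if $\widetilde C_{n,m}$ is replaced by a finite cover. By Proposition \ref{prop:basic}(2), the degree of the $j$-th term of $J_\sigma$ is at most $Mq^{-j}$ times the denominator. Hence $\eps(n)=\lim_{m\to\infty}\eps(n,m)$ exists, and
\begin{equation}\label{eq:tail}
0\le\eps(n)\le M,\qquad |\eps(n)-\eps(n,m)|\le Mq^{-m}.
\end{equation}

Now fix an ultrafilter $\U$ and an integer $m$. For $j\le m$, the integer $\delta_{n+j}/\delta_n\le q^{2j}$ takes the same value $r_j$ for almost all $n$. Put $r=r_m$, and number the morphisms $\sigma$ as $\sigma_1,\dots,\sigma_r$. The maps $\xi_{n+m}\circ\sigma_i$ send $\widetilde C_{n,m}$ to the $r$-fold fiber power of $f^m\colon X\to X$. For almost all $n$ the image lies in one irreducible component. This component is finite over $X$ and its image contains infinitely many $W_n$, so it is a surface dominating $X$.

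Let $\Gamma$ be a resolution of this surface, which we blow up further whenever necessary. It carries projections $p_1,\dots,p_r\colon\Gamma\to X$, and receives morphisms $\gamma_n\colon\widetilde C_{n,m}\to\Gamma$ for almost all $n$. Put
\[
p_i^{(j)}=f^{m-j}\circ p_i,\qquad \pi=p_i^{(0)},\qquad H_\Gamma=\pi^*H\equiv q^j(p_i^{(j)})^*H .
\]
We have $p_i^{(j)}=p_{i'}^{(j)}$ if and only if $\sigma_i^{(j)}=\sigma_{i'}^{(j)}$ for almost all $n$. So there are $r_j$ distinct maps $p_i^{(j)}$, each occurring for the same number of indices $i$.

The curve $\widetilde C_{n,m}$ is the Galois closure of a map $\P^1\to\P^1$ of degree $r$, so its genus is bounded independently of $n$. The image of $\gamma_n$ has $H_\Gamma$-degree at least $N_n$. We are therefore in the setting of Proposition \ref{prop:ineq}, and we use its notation $\beta$ and $\mu$.

We may assume that all $p_i^{(j)}$ factor through $X^\circ$. Then $J_i=\sum_{j=1}^m(p_i^{(j)})^*J$ is the zero divisor of $\det\Omega_\pi\to\det\Omega_{p_i}$, and $\gamma_n^*J_i=J_{\sigma_i}$. After blowing up, the positive and negative parts of each $J_i-J_{i'}$ have disjoint supports. Taking the positive part then commutes with $\gamma_n^*$, and so
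\begin{equation}\label{eq:eps}
\lim_\U\eps(n,m)=\max_{i,i'}\beta\bigl((J_i-J_{i'})^+\bigr).
\end{equation}

\step{2} \emph{Comparison of two levels.}
We claim that there is a constant $M'$ such that, for every ultrafilter $\U$ and every $t\ge1$,
\begin{equation}\label{eq:two}
\lim_\U\eps(n)\cdot\lim_\U\eps(n+t)\le M'q^{-t}.
\end{equation}

Take $m>t$ and use the surface $\Gamma$ of Step 1. The number $\eps(n+t,m-t)$ is computed on $\widetilde C_{n,m}$ by a pair $\sigma,\tau$ with $\sigma^{(t)}=\tau^{(t)}$. For such a pair the first $t$ terms of $J_\sigma-J_\tau$ cancel. The denominator for the level $n+t$ is $q^{-t}$ times that for the level $n$. So there are indices $i,i'$ with $p_i^{(t)}=p_{i'}^{(t)}=:p$ and
\[
\beta\bigl((J_i-J_{i'})^+\bigr)=q^{-t}\lim_\U\eps(n+t,m-t).
\]

Put $\E=\Omega_{p_1}+\dots+\Omega_{p_r}$ and $\E'=\Omega_{p_i}+\Omega_{p_{i'}}$, which we may assume to be locally free, and put $\eta=2q^{-m}$. The sheaf $\Omega_X(2H)$ is globally generated, and $\eta H_\Gamma\equiv2p_l^*H$ for every $l$. So every $\Omega_{p_l}\langle\eta H_\Gamma\rangle$ is nef. Hence $\E\langle\eta H_\Gamma\rangle$ and $\E'\langle\eta H_\Gamma\rangle$ are nef, being quotients of direct sums of these. Let $c$ and $c'$ be their first Chern classes.

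The zero divisor of $\det\Omega_\pi\to\det\E'$ dominates both $J_i$ and $J_{i'}$. So $c'$ is the sum of $(J_i-J_{i'})^+$, an effective divisor, and the nef class $c_1(\Omega_{p_{i'}}\langle\eta H_\Gamma\rangle)$. The same argument applies to $c$ and any pair of indices. Therefore
\[
\beta(c')\ge q^{-t}\lim_\U\eps(n+t,m-t),\qquad \beta(c)\ge\lim_\U\eps(n,m).
\]

On the other hand, $\E'/\Omega_p$ is a quotient of $\Omega_{p_i}/\Omega_p\oplus\Omega_{p_{i'}}/\Omega_p$. Comparing lengths along curves, we see that $p_i^*\kappa+p_{i'}^*\kappa-p^*\kappa-c_1(\E')$ is effective. Since $\mu((p_l^{(j)})^*\kappa)=q^{-j}\kappa\cdot H/H^2$, we get
\[
0\le\mu(c')\le M_1q^{-t},\qquad\text{where } M_1=4+3|\kappa\cdot H|/H^2 .
\]
Proposition \ref{prop:ineq} now gives
\[
\lim_\U\eps(n,m)\cdot\Bigl(q^{-t}\lim_\U\eps(n+t,m-t)-12q^{-m}\Bigr)\le3M_1^2q^{-2t}.
\]
Letting $m\to\infty$ and using \eqref{eq:tail}, we obtain \eqref{eq:two} with $M'=3M_1^2$.

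Applying \eqref{eq:two} to the translates of $\U$, we see that the numbers $a_t=\lim_\U\eps(n+t)$ satisfy $a_ta_{t'}\le M'q^{-|t-t'|}$ for $t\ne t'$. Hence
\begin{equation}\label{eq:zero}
\lim_{t\to\infty}\lim_\U\eps(n+t)=0\qquad\text{for every ultrafilter }\U .
\end{equation}

\step{3} \emph{Choice of the ultrafilter.}
For an ultrafilter $\U$ and $j\in\Z$, define $\beta_j\in\mathbb H$ by
\[
\beta_j\cdot D=\lim_\U\frac{\deg\xi_{n+j}^*D}{N_{n+j}}\qquad\text{for Cartier classes }D.
\]
This is legitimate because the $W_n$ are distinct and $H$ is big on every model. We have $\beta_j\cdot H=1$ and $f_*\beta_{j+1}=q\beta_j$. So $\beta_{j+1}-q^{-1}f^*\beta_j$ lies in $H^\perp$, and
\[
\|\beta_{j+1}-q^{-1}f^*\beta_j\|^2=\beta_j^2-\beta_{j+1}^2 .
\]
Since $\beta_j^2\ge0$ for all $j$, this norm tends to $0$ as $j\to\infty$.

Since $N_n\to\infty$, there are infinitely many $n$ such that $N_l\ge N_n$ for all $l\ge n$. Let $\V$ be an ultrafilter containing this set. The numbers $v_t=\lim_\V N_{n+t}/N_n$ for $t\geq0$ are finite and at least $1$. So there are $t_0<t_1<\cdots$ with $v_t\ge v_{t_i}/2$ for all $t\ge t_i$. From now on, $\U$ is the ultrafilter defined by
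\[
\lim_\U x_n=\lim_{i\to\V}\ \lim_{n\to\V}x_{n+t_i}.
\]
Applying \eqref{eq:zero} and the preceding paragraph to $\V$, we find that $\U$ has the following properties:
\begin{equation}\label{eq:U}
\lim_\U\eps(n)=0,\qquad f^*\beta_j=q\beta_{j+1}\ \ (j\in\Z),\qquad r_j\ge q^j/2\ \ (j\ge0).
\end{equation}
For the last one, note that $r_j=q^j\lim_\U N_{n+j}/N_n$.

\step{4} \emph{Null curves.}
For an irreducible curve $D\subset X$, let $D_{X'}$ be its strict transform on a model $X'$. The number $\beta_0\cdot D_{X'}\ge0$ does not increase when $X'$ is blown up. Call $D$ \emph{null} if the infimum of these numbers is $0$. We show that null curves have bounded degree.

Let $T$ be the union of the totally invariant periodic cycles that meet the finite set $W_0\cap W_1$. We first claim that
\begin{equation}\label{eq:atom}
\beta_0\cdot E=0\quad\text{for every curve $E$ on a model that lies over a point $x\notin T$.}
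\end{equation}
This is clear if $x$ lies on only finitely many $W_n$. Otherwise $f^{n-1}(x)\in W_0\cap W_1$ for infinitely many $n$, so $x$ falls into a periodic cycle that meets $W_0\cap W_1$. As $x\notin T$, this cycle is not totally invariant, and $f$ has local degree less than $q^2$ at one of its points. Hence the local degree $e_l$ of $f^l$ at $x$ is $o(q^{2l})$.

The class $f^l_*E$ is supported over $f^l(x)$. The part $E'$ of $(f^l)^*f^l_*E$ that lies over $x$ satisfies $\|E'\|^2=e_l\|f^l_*E\|^2$. From $\|f^l_*E\|^2=-E\cdot E'\le\|E\|\,\|E'\|$ we get $\|f^l_*E\|\le\sqrt{e_l}\,\|E\|$. By \eqref{eq:U} and \eqref{eq:CS},
\[
0\le\beta_0\cdot E=q^{-l}\beta_{-l}\cdot f^l_*E\le q^{-l}\sqrt{e_l}\,\|E\|\longrightarrow0 .
\]
This proves \eqref{eq:atom}.

We may assume that there are infinitely many null curves. By Corollary \ref{cor:rat}(2), there is a non-constant rational function $u$ whose divisor on $X$ is $\sum a_iD_i$ with all $D_i$ null. Let $F$ be the Cartier class of a fiber of $u$. Given $\lambda>0$, take a model $X'$ on which $u$ is a morphism and $\beta_0\cdot(D_i)_{X'}<\lambda$ for all $i$. The divisor of $u$ on $X'$ consists of the $(D_i)_{X'}$ and exceptional curves. By \eqref{eq:atom}, for almost all $n$ the function $u\circ\xi_n$ has at most $\lambda N_n\sum|a_i|$ zeros and poles outside $\xi_n^{-1}(T)$, counted with multiplicity.

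By Corollary \ref{cor:rat}(3), the set $\xi_n^{-1}(T)$ has at most one point, which cannot be both a zero and a pole. So $\deg(u\circ\xi_n)\le\lambda N_n\sum|a_i|$. As $\lambda$ is arbitrary, $\beta_0\cdot F=0$. Then $\beta_0-F/(F\cdot H)$ lies in $H^\perp$ and has square $\beta_0^2\ge0$, so it vanishes. Consequently every null curve $D$ lies in a fiber of $u$, and $H\cdot D\le H\cdot F$.

\step{5} \emph{End of the proof.}
Put $R_j=f^j(R)$. We may assume that these curves are pairwise distinct. Choose $a$ so large that every ramification curve $R'$ whose orbit meets that of $R$ satisfies $f^b(R')=R_a$ for some $b\ge1$. Since the orbit of $R$ is infinite, the following holds for all ramification curves $R'$, all $l\ge0$ and all $j\ge a$:
\begin{equation}\label{eq:orb}
f^l(R')=R_j\quad\Longrightarrow\quad l>j-a\ \text{ and }\ f^{l-(j-a)}(R')=R_a .
\end{equation}
In particular, no $R_j$ with $j\ge a$ is a ramification curve. By Step 4, it suffices to show that $R_j$ is null whenever $j\ge a$ and $H\cdot R_j\ge4H\cdot R_a$.

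Fix such a $j$, take $m>j$, and use the surface $\Gamma$ of Step 1. Let $R_\Gamma$ be the part of the pullback of $R$ by $p_1^{(j)}$ whose components dominate $R$, with their multiplicities. Then $R_\Gamma\le J_1$. Let $D$ be a component of $R_\Gamma$, so that $\pi(D)=R_j$.

We claim that $D$ is a component of $J_i$ for at most half of the indices $i$. If $D$ is a component of $J_i$, then some $p_i^{(l)}(D)$ is a ramification curve, and \eqref{eq:orb} gives $p_i^{(j-a)}(D)=R_a$. The map $f^{j-a}$ is \'etale at the generic point of $R_a$. So distinct maps $p_i^{(j-a)}$ that send $D$ onto $R_a$ restrict to distinct lifts $D\to R_a$ of $\pi|_D$. Their number is therefore at most
\[
\deg(f^{j-a}|_{R_a})=q^{j-a}\,\frac{H\cdot R_a}{H\cdot R_j}\le\frac{q^{j-a}}4\le\frac{r_{j-a}}2 .
\]
Each of the $r_{j-a}$ maps occurs for equally many $i$, so the claim follows.

The claim gives $\frac1r\sum_i(J_1-J_i)^+\ge\frac12R_\Gamma$. By \eqref{eq:eps}, \eqref{eq:tail} and \eqref{eq:U}, we get $\beta(R_\Gamma)\le2Mq^{-m}$.

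Apply flattening to $p_1^{(j)}$ to get a model $X'$ whose normalization $\Gamma'$ in $\C(\Gamma)$ dominates $\Gamma$. Since $\Gamma'\to X'$ is finite, the pullback of $R_{X'}$ to $\Gamma'$ is the strict transform of $R_\Gamma$. Hence
\[
2Mq^{-m}\ge\beta(R_\Gamma)\ge q^{-j}\beta_j\cdot R_{X'}=q^{-2j}\beta_0\cdot f^j_*R_{X'} .
\]
On a suitable model, $f^j_*R_{X'}$ is an effective integral divisor containing the strict transform of $R_j$. Since $m$ is arbitrary, $R_j$ is null.
\end{proof}

\section{Preimages Question on surfaces}\label{s:end}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:A}]
If the theorem is false, then a tower exists by Proposition \ref{prop:red}. By Proposition \ref{prop:pcf}, some ramification curve $R$ has an infinite forward orbit. The degrees $H\cdot f^j(R)$ are unbounded by Proposition \ref{prop:web}, and bounded by Theorem \ref{thm:deg}. This is a contradiction.
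\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Consider the points of degree at most $d$ whose orbits meet $Y$.

(1) We use induction on $r$, the case $r=0$ being Theorem \ref{thm:A}. Let $\pi\colon X\to X_{r-1}$ be the given morphism. By the induction hypothesis for $\pi(Y)$, our points enter $\pi^{-1}(\pi(Y))$ in a bounded number of steps. This is an invariant projective scheme of dimension at most two, so Theorem \ref{thm:A} applies to it.

(2) Let $Y_i$ be the projections of $Y$ to the factors. By Theorem \ref{thm:A}, our points enter $\prod_iY_i$ in a bounded number of steps. As $\dim Y_i\le1$, part (1) applies to this product.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
The three forms have no common zero, so $f$ is a finite morphism. It maps both $Y$ and the line $W=\{x=y\}$ into $Y$. In the chart $z=1$, the origin is fixed and the linear part of $f$ there is $(x,y)\mapsto(2x,0)$. So $(x-y)\circ f^s$ has a non-zero linear part, and the origin is a smooth rational point of the curve $f^{-s}(W)\subset f^{-s-1}(Y)$. This curve therefore has infinitely many $\Q_v$-points. Its intersection with $f^{-s}(Y)$ is the finite set $f^{-s}(W\cap Y)$.
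\end{proof}

\end{document}
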